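\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\psibar}{\bar\psi}
\newcommand{\tq}{\tilde q}
\newcommand{\tw}{\tilde w}
\newcommand{\tp}{\tilde p}
\newcommand{\tl}{\tilde\lambda}

\title{Monotone Partition Functions and Extremal Graphs\\ for Forests and the Random Cluster Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for $0<q<1$ the random cluster partition function of any graph of average degree $d$ is at most its Bethe value on the $d$-regular tree. For integer $d$ the bound is attained asymptotically by graphs of large girth. For forests we obtain the bound $\big((d-1)^{d-1}/(d^2-2d-1)^{d/2-1}\big)^n$, which Bencs and Csikv\'ari conjectured for regular graphs on $n$ vertices. We also find the largest growth rates of the number of acyclic orientations, of the number of connected spanning subgraphs and of the all-terminal reliability. The method is Crawford's treatment of hyperbolic $\sigma$-models: a deformation reduces the problem to a ratio of partition functions, and a dual representation shows that the partition function is monotone in the coupling that changed. The same deformation gives the free energy on locally tree-like regular graphs for all $0<q\le 2$.
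\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a finite graph with $n$ vertices and $m$ edges. Parallel edges are allowed, and two of them form a cycle of length two. Loops are not allowed. We write $d_v$ for the degree of $v$ and $d=2m/n$ for the average degree. For $A\subset E$, the components of $(V,A)$ are called clusters, $k(A)$ is their number, and $c(A)=|A|-n+k(A)$ is the cycle rank. The partition function of the random cluster model is
\begin{equation}
Z_G(q,w)=\sum_{A\subset E}q^{k(A)}w^{|A|},\qquad q,w>0 .
\end{equation}
As $q\to0$ it degenerates in two classical ways. If $w=q$, then $q^{-n}Z_G$ tends to the number $F(G)$ of acyclic subsets of $E$, which we call forests. If $w$ is fixed, then $q^{-1}Z_G$ tends to
\[
C_G(w)=\sum_{A:\,k(A)=1}w^{|A|}.
\]
Here $C_G(1)$ counts connected spanning subgraphs. The all-terminal reliability, that is, the probability that $G$ stays connected when each edge is kept with probability $p$, equals $(1-p)^mC_G(p/(1-p))$.

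We ask how large these quantities can be when $n$ and $m$ are given. To describe the answer, put $t=q-1$. If $w\le q/(d-2)$, let $r=1$. Otherwise let $r$ be the solution in $(0,1)$ of
\begin{equation}\label{E:r}
w\,(r-r^{d-1})=(1-r)(1+t\,r^{d-1}).
\end{equation}
Lemma \ref{L:dual} shows that it exists and is unique in all the cases we use, including $q=0$. Define
\begin{equation}\label{E:Phi}
\Phi_d(q,w)=\frac{(1+w+t\,r^{d-1})^{d/2}}{(1+t\,r^{d})^{d/2-1}} .
\end{equation}
For integer $d$, \eqref{E:r} is the fixed point equation of the Potts model on the $d$-regular tree, and $\log\Phi_d$ is the corresponding Bethe free energy.

\subsection{Overview and Motivation}

For $q\ge1$, Ruozzi \cite{Ruo} proved that the Bethe approximation is a \emph{lower} bound for $Z_G$. On regular graphs of large girth the free energy is known to converge to the Bethe value when $q\ge2$. This was proved by Dembo, Montanari, Sly and Sun \cite{DMSS} for integer $q$ and even $d$, and by Bencs, Borb\'enyi and Csikv\'ari \cite{BBC} in general; see also \cite{HJP}.

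For $q<1$ the FKG inequality fails, and one expects the Bethe approximation to be an \emph{upper} bound. The case of forests has received the most attention. Kahale and Schulman \cite{KS} showed that $F(G)^{1/n}\le d+\frac12+O(1/d)$ for $d$-regular graphs. Borb\'enyi, Csikv\'ari and Luo \cite{BCL} settled the case $d=3$, improved the bounds for small $d$, and studied connected subgraphs as well. Bencs and Csikv\'ari \cite{BC2} proved $F(G)^{1/n}\le d$ and conjectured that the optimal bound is
\begin{equation}\label{E:gamma}
\gamma_d=\frac{(d-1)^{d-1}}{(d^2-2d-1)^{d/2-1}} .
\end{equation}
This would be the analogue for forests of McKay's bound on spanning trees \cite{McK}. It is known to follow from the negative correlation conjecture for forests \cite{GW,BCL,BC1}. That conjecture is open; see \cite{CR,TZ} for recent progress. Two older questions drop the regularity assumption. Among graphs with $n$ vertices and $m$ edges, which have the most acyclic orientations \cite{Lin}, and which are the most reliable \cite{Boe}?

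Our approach comes from Crawford's paper \cite{Cr} on the $\HH^{2|2N}$ $\sigma$-models. He bounds correlations in two steps. First, a deformation of the field produces an explicit factor times a ratio of partition functions with different couplings. Second, a purely Grassmann representation shows that the partition function is a polynomial which is monotone in the couplings, so the ratio is at most one. For $N=2$ the Grassmann model is the $\HH^{0|2}$ model, whose partition function counts forests \cite{CJSSS,BCHS}.

We follow the same two steps, with a different deformation and a different coupling. Rescaling the Grassmann field turns a supercritical forest model into a subcritical one, except that the hopping term comes out too large. The partition function decreases in the hopping term, so that term may be lowered to its subcritical value. For subcritical forests it is enough to forget the constraint of having no cycles. For $q>0$ there is no Grassmann integral, but we find a coupling that plays the part of the hopping term.

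\subsection{Summary of Results and Discussion}

\begin{theorem}[The upper bound]\label{T:main}
Let $0<q<1$ and $w>0$. Every graph with $n$ vertices and average degree $d>2$ satisfies
\[
Z_G(q,w)\le\Phi_d(q,w)^n .
\]
\end{theorem}

The two limits $q\to0$ are covered by the next two statements.

\begin{corollary}[Forests and acyclic orientations]\label{C:forest}
Every graph with $n$ vertices and average degree $d\ge3$ has at most $\gamma_d^{\,n}$ forests and at most $\gamma_d^{\,n}$ acyclic orientations. For integer $d$, the constant $\gamma_d$ cannot be lowered in either statement.
\end{corollary}

This proves the conjecture of \cite{BC2}, without assuming regularity. For example, $\gamma_4=27/7$.

\begin{corollary}[Connected subgraphs and reliability]\label{C:conn}
For $d>2$ and $w>0$ there is $K=K(d,w)$ such that every graph with $n$ vertices and average degree $d$ satisfies $C_G(w)\le Kn\,\Phi_d(0,w)^n$. For integer $d$, the constant $\Phi_d(0,w)$ cannot be lowered.
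\end{corollary}

Thus, to exponential order, regular graphs of large girth are the most reliable networks with their numbers of vertices and edges, for every $p$ at once. For $d=3$, the largest growth rate of the number of connected spanning subgraphs is $\Phi_3(0,1)=\big(\frac{1+\sqrt5}{2}\big)^{5/2}/\sqrt2\approx2.355$.

Let $N_\ell(G)$ be the number of cycles of length at most $\ell$. A sequence of $d$-regular graphs $G_j$ on $n_j$ vertices is \emph{locally tree-like} if $N_\ell(G_j)/n_j\to0$ for every $\ell$. Graphs of diverging girth are an example.

\begin{theorem}[The free energy]\label{T:limit}
Let $d\ge3$ be an integer, $0<q\le2$ and $w>0$. If $(G_j)$ is a locally tree-like sequence of $d$-regular graphs, then
\[
Z_{G_j}(q,w)^{1/n_j}\longrightarrow\Phi_d(q,w).
\]
If $q<1$, no other sequence of $d$-regular graphs has this limit.
\end{theorem}

This shows that Theorem \ref{T:main} is sharp. It also covers the range $1<q<2$, which \cite{BBC} left open.

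The main step behind these results is a monotonicity statement. For parameters $s>0$, $\eta\ne-s$ and $\lambda\in\R^V$, set
\begin{equation}\label{E:coords}
\tau=-\frac{s(1+s)}{\eta+s},\qquad y_v=-\frac{\lambda_v(1+s)^{d_v}}{\tau},
\end{equation}
and define, with the product running over the clusters $C$ of $A$,
\begin{equation}\label{E:Xi}
\Xi(\lambda;\eta,s)=(1+s)^{-m}\sum_{A\subset E}s^{|A|}\prod_{C}\Big(1+\tau\prod_{v\in C}y_v\Big).
\end{equation}
This is the random cluster model with cluster weight $1+\tau$, edge weight $s$ and external fields $y_v$, written in new coordinates. Call $(\lambda,\eta,s)$ \emph{admissible} if all its entries are non-negative and $\Xi(\lambda\mathbf 1_U;\eta,s)>0$ for every $U\subset V$.

\begin{theorem}[Monotonicity]\label{T:mono}
For every graph $G$:
\begin{itemize}
\item $\Xi$ is a polynomial in $(\lambda,\eta,s)$, and it does not depend on $s$ if $G$ has no cycles.
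\item All Taylor coefficients of $-\log\Xi$ at the origin are non-negative.
\item The Taylor series converges to $-\log\Xi$ at every admissible point.
\end{itemize}
In particular, lowering $s$ from an admissible point cannot decrease $\Xi$.
\end{theorem}

The parameters $\lambda$ and $\eta$ describe a two-state model that agrees with the random cluster model on trees. This is the rank two approximation of \cite{BBC}. What we add is the third parameter $s$, which sees only cycles, and the monotonicity in it. To prove Theorem \ref{T:mono} we write $\Xi$ as a hard-core gas with negative activities and use the theory of Shearer \cite{She} and Scott and Sokal \cite{SS}. For reliability, a gas of this kind underlies the cluster-popping algorithm of \cite{GP,GJ}.

For forests the Grassmann representation gives a bound adapted to the individual graph. Given weights $\beta_e>0$ and $\rho\in[0,\infty)^V$, let $b_e(\rho)\in(0,\beta_e]$ solve
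\[
b_e(1+b_e)=\beta_e(1+\beta_e)\,e^{-\rho_u-\rho_v},\qquad e=uv .
\]
With $x_v=1+\sum_{e\ni v}\beta_e$, define
\[
\CB(\rho)=\sum_{v}\big(x_ve^{-\rho_v}+\rho_v-1\big)+\sum_{e}\big(\log(1+b_e(\rho))-2b_e(\rho)\big).
\]

\begin{theorem}[Weighted forests]\label{T:weighted}
For every graph, all weights $\beta_e>0$ and every $\rho\in[0,\infty)^V$,
\[
\sum_{F\text{ forest}}\ \prod_{e\in F}\beta_e\le e^{\CB(\rho)} .
\]
\end{theorem}

We do not claim that our bounds are sharp for non-integer $d$. Our arguments neither use nor prove negative correlation.

Section \ref{S:ratio} reduces Theorems \ref{T:main} and \ref{T:limit} to the study of one ratio of partition functions. Section \ref{S:grass} treats forests through the Grassmann representation. Theorem \ref{T:mono} is proved in Section \ref{S:mono}, the upper bounds in Section \ref{S:upper}, and Theorem \ref{T:limit} in Section \ref{S:limit}.

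\section{Reduction to a Ratio of Partition Functions}\label{S:ratio}

For $S\subset V$, let $E(S)$ be the set of edges with both ends in $S$.

\begin{lemma}\label{L:expand}
With $\tau$ as in \eqref{E:coords},
\begin{equation}\label{E:expand}
\Xi(\lambda;\eta,s)=\sum_{S\subset V}\prod_{v\in S}(-\lambda_v)\sum_{A\subset E(S)}\tau^{c(A)}(-\eta-s)^{|A|}(1+s)^{|E(S)\setminus A|}.
\end{equation}
\end{lemma}

\begin{proof}
Expand the product in \eqref{E:Xi}. Call a cluster \emph{marked} if its second term is chosen, and let $S$ be the union of the marked clusters. No edge of $A$ joins $S$ to its complement. Summing over the edges inside the complement gives $1+s$ to the power
\[
|E(V\setminus S)|=m-\sum_{v\in S}d_v+|E(S)|.
\]
A set $A\subset E(S)$ has $|S|-|A|+c(A)$ clusters in $S$. It remains to use $\tau y_v(1+s)^{-d_v}=-\lambda_v$ and $s/\tau=(-\eta-s)/(1+s)$.
\end{proof}

We now define the deformation. Assume that either $0\le q<1$ and $d>2$, or $1<q\le2$ and $d\ge3$ is an integer. Put
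\begin{equation}\label{E:eta}
\eta=-w-\frac{w(1+w)}{t},\qquad
\tau_s=-\frac{s(1+s)}{\eta+s},\qquad
y_s=\frac{t}{\tau_s}\Big(\frac{1+s}{1+w}\Big)^d\qquad(0<s\le w).
\end{equation}
If $t<0$ then $\eta>0$, because $|t|\le1$. If $t>0$ then $\eta+s<0$. In both cases $\tau_s$ has the sign of $t$, and $\tau_w=t$, $y_w=1$. The \emph{dual parameters} are
\[
\tilde t=t\,r^d,\qquad \tq=1+\tilde t,\qquad \tw=r(1+w)-1,\qquad \tp=\frac{\tw}{\tq+\tw}.
\]

\begin{lemma}\label{L:dual}
If $w>q/(d-2)$, then \eqref{E:r} has exactly one solution in $(0,1)$. For every $w>0$:
\begin{enumerate}
\item[(a)] $0<\tw\le w$ and $\tau_{\tw}=\tilde t$;
\item[(b)] $|\tau_s|\le|t|$ and $0<y_s<1$ for $\tw<s<w$;
\item[(c)] $\tp\le1/(d-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $w\le q/(d-2)$, then $r=1$ and $(\tq,\tw)=(q,w)$, and (a)--(c) are immediate. Assume $w>q/(d-2)$.

Equation \eqref{E:r} reads $w=f_t(r)$, where
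\begin{equation}\label{E:f}
f_t(r)=\frac{1+t\,r^{d-1}}{g(r)},\qquad g(r)=\frac{1-r^{d-1}}{1-r}-1 .
\end{equation}
Since $r^{d-1}$ is strictly convex, $g'>0$ on $(0,1)$. Also $g(0)=0$ and $g(1-)=d-2$. So for $t\le0$ we have $f_t'<0$, and $f_t$ decreases from $\infty$ to $q/(d-2)$. For $0<t\le1$ and integer $d$, write $f_t=(1-t)f_0+tf_1$ and note that
\[
\frac1{f_1(e^{-u})}=\sum_{j=1}^{d-2}\frac{\cosh\big((j-\frac{d-1}2)u\big)}{2\cosh\big(\frac{d-1}2u\big)}
\]
is strictly decreasing in $u>0$. So $f_t$ is again strictly decreasing, with the same limits. This gives existence and uniqueness of $r$.

Since $1+tr^{d-1}>1-r^{d-2}$, equation \eqref{E:r} gives $w>(1-r)/r$. Hence $0<\tw<w$.

The number $\tau_s$ is characterised by $(1+s)(1+s/\tau_s)=1-\eta=(1+w)(1+w/t)$. Write $\varrho=(1+s)/(1+w)$. Then $y_s=1$ means $\tau_s=t\varrho^d$, which holds if and only if
\[
s=\varrho^{d-1}\big(w+t(1-\varrho)\big).
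\]
Substituting $s=\varrho(1+w)-1$ turns this into \eqref{E:r} for $\varrho$. So $y_s=1$ exactly for $s=\tw$ and $s=w$. This proves (a).

Differentiation gives
\begin{equation}\label{E:derivs}
\frac{d}{ds}\log|\tau_s|=\frac{1+2s+\tau_s}{s(1+s)},\qquad
\frac{d}{ds}\log y_s=\frac{(d-2)s-(1+\tau_s)}{s(1+s)} .
\end{equation}
The first derivative is positive: this is clear for $t>0$, and for $t<0$ we have $|\tau_s|<1+s$ because $\eta>0$. The second is positive at $s=w$. Therefore $y_s<1$ on $(\tw,w)$, which proves (b). It follows that the second derivative in \eqref{E:derivs} is at most zero at $s=\tw$. This says $(d-2)\tw\le\tq$, which is (c).
\end{proof}

Let $\E_p$ denote expectation when each edge belongs to $A$ independently with probability $p$. Put
\[
\lambda_v=-t\,(1+w)^{-d_v},\qquad \tl_v=-\tilde t\,(1+\tw)^{-d_v}.
\]
Then
\begin{equation}\label{E:lam}
\lambda_v/\tl_v=r^{\,d_v-d}.
\end{equation}

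\begin{lemma}\label{L:ratio}
For $q>0$, and $q,d$ as above, every graph of average degree $d$ satisfies
\begin{equation}\label{E:ratio}
Z_G(q,w)=\Phi_d(q,w)^n\cdot\frac{\Xi(\lambda;\eta,w)}{\Xi(\tl;\eta,\tw)}\cdot\E_{\tp}\big[\tq^{\,c(A)}\big].
\end{equation}
\end{lemma}

\begin{proof}
At both points $(\lambda,\eta,w)$ and $(\tl,\eta,\tw)$, all the fields $y_v$ in \eqref{E:coords} equal one. Thus $Z_G(q,w)=(1+w)^m\,\Xi(\lambda;\eta,w)$. Using Lemma \ref{L:dual}(a) and $k(A)=n-|A|+c(A)$, we also get
\[
(1+w)^m\,\Xi(\tl;\eta,\tw)=r^{-m}Z_G(\tq,\tw)=\tq^{\,n-m}\Big(\frac{\tq+\tw}{r}\Big)^m\,\E_{\tp}\big[\tq^{\,c(A)}\big].
\]
Finally, $(\tq+\tw)/r=1+w+tr^{d-1}$ and $m=dn/2$.
\end{proof}

For $q<1$ the last factor in \eqref{E:ratio} is at most one. So Theorem \ref{T:main} will follow once the ratio is shown to be at most one.

\section{The Grassmann Representation and Forests}\label{S:grass}

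\subsection{Gases with negative activities}

Attach a variable $a(C)$ to each non-empty $C\subset V$. For $U\subset V$ let
\[
P_U(a)=\sum_{\{C_1,\dots,C_j\}}\ \prod_{i=1}^j\big(-a(C_i)\big),
\]
where the sum runs over all families of disjoint non-empty subsets of $U$, including the empty family. Say that $a\ge0$ is admissible if $P_U(a)>0$ for all $U\subset V$. The following lemma is known \cite{She,SS}; we include its short proof.

\begin{lemma}\label{L:gas}
The power series $-\log P_V$ has non-negative coefficients, and it converges to $-\log P_V(a)$ at every admissible $a$. In particular, if $a$ is admissible and $0\le a'\le a$, then $P_V(a')\ge P_V(a)$.
\end{lemma}

\begin{proof}
Fix an admissible $a$. We show by induction on $|U|$ that, for $v\in U$, the series $L_{U,v}=\log(P_{U\setminus v}/P_U)$ has non-negative coefficients and converges at $a$. Splitting according to the set that contains $v$ gives
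\[
\frac{P_U}{P_{U\setminus v}}=1-M,\qquad M=\sum_{v\in C\subset U}a(C)\,\frac{P_{U\setminus C}}{P_{U\setminus v}} .
\]
Each ratio in $M$ is the exponential of a sum of series $L_{U',u}$ with $U'\subset U\setminus v$. So $M$ has non-negative coefficients and converges at $a$, where its value is less than one by admissibility. Hence $L_{U,v}=-\log(1-M)$ has the required properties.

The series $-\log P_V$ is a sum of $n$ series $L_{U,v}$. The formal identity $P_V\,e^{-\log P_V}=1$ holds at every point of absolute convergence, and so both at $a$ and at $a'$.
\end{proof}

\subsection{The $\HH^{0|2}$ model}

Let $\psibar_v,\psi_v$ be Grassmann generators, normalised so that $\int e^{\psibar\cdot M\psi}=\det M$. For $x\in(0,\infty)^V$ and $\eta,s\in[0,\infty)^E$ define
\[
\CP(x;\eta,s)=\int\exp\Big(\sum_vx_v\psibar_v\psi_v-\sum_{e=uv}s_e(\psibar_u\psi_v+\psibar_v\psi_u)-\sum_{e=uv}(\eta_e-s_e^2)\psibar_u\psi_u\psibar_v\psi_v\Big).
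\]
We call $s$ the hopping term. Let $\CP_U$ be the same integral for the subgraph induced on $U$, with the same parameters. Expanding the quartic term gives
\begin{equation}\label{E:match}
\CP=\sum_{\mathfrak m\text{ matching}}\ \prod_{e\in\mathfrak m}(s_e^2-\eta_e)\ \det M_{V\setminus V(\mathfrak m)},
\end{equation}
where $M_{vv}=x_v$ and $M_{uv}=-\sum_{e=uv}s_e$. Expanding the determinants over permutations then gives $\CP_U=P_U(a)\prod_{v\in U}x_v$, with
\begin{equation}\label{E:agrass}
a(C)\prod_{v\in C}x_v=\sum_{e:\,V(e)=C}\eta_e+2\sum_{\substack{\text{cycles }\gamma:\\ V(\gamma)=C}}\ \prod_{e\in\gamma}s_e .
\end{equation}
So $s$ enters only through cycles, and the activities increase with $s$.

The $\HH^{0|2}$ model is the case $s=\beta$, $\eta=\beta(1+\beta)$. The next identity is that of \cite{CJSSS}; see also \cite[Theorem 1.4]{Cr} and \cite{BCHS}.

\begin{lemma}\label{L:forest}
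If $x_v=1+h_v+\sum_{e\ni v}\beta_e$ with $h_v\ge0$, then
\[
\CP\big(x;\beta(1+\beta),\beta\big)=\sum_{F\text{ forest}}\ \prod_{e\in F}\beta_e\prod_{T\text{ tree of }F}\Big(1+\sum_{v\in T}h_v\Big).
\]
\end{lemma}

\begin{proof}
By the matrix tree theorem, the determinant in \eqref{E:match} is a weighted sum over forests in which each tree contains either exactly one vertex of $V(\mathfrak m)$, or none and a root $v$ of weight $1+h_v$. Add the edges of $\mathfrak m$, each with weight $-\beta_e$. We obtain all forests in which each tree has either a root or one distinguished edge, the latter carrying a sign $-1$. A tree $T$ therefore contributes $\sum_{v\in T}(1+h_v)-(|T|-1)$.
\end{proof}

\subsection{Proof of Theorem \ref{T:weighted}}

The function $\CB$ tends to infinity at infinity in $[0,\infty)^V$, so it has a minimiser $\rho$ there. It is enough to prove the bound for this $\rho$. Write $b=b(\rho)$. For $e\ni v$ we have $\partial b_e/\partial\rho_v=-b_e(1+b_e)/(1+2b_e)$, and hence
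\begin{equation}\label{E:chi}
\frac{\partial}{\partial\rho_v}\big(\log(1+b_e)-2b_e\big)=b_e,\qquad
\frac{\partial\CB}{\partial\rho_v}=1+\sum_{e\ni v}b_e-x_ve^{-\rho_v}.
\end{equation}
The last expression vanishes if $\rho_v>0$. If $\rho_v=0$, it is non-negative by minimality and non-positive because $b\le\beta$. So in all cases
\[
x_ve^{-\rho_v}=1+\sum_{e\ni v}b_e,\qquad\text{and therefore}\qquad \CB(\rho)=\sum_v\rho_v+\sum_e\log(1+b_e).
\]

Now rescale $\psi_v$ and $\psibar_v$ by $e^{-\rho_v/2}$. This gives
\[
\CP\big(x;\beta(1+\beta),\beta\big)=e^{\sum_v\rho_v}\,\CP\big(xe^{-\rho};b(1+b),s\big),\qquad s_e=\beta_ee^{-(\rho_u+\rho_v)/2}.
\]
The rescaling leaves the activities \eqref{E:agrass} unchanged. They are admissible, by Lemma \ref{L:forest} applied to induced subgraphs, with the edges leaving $U$ absorbed into $h$. Moreover
\[
s_e^2=b_e(1+b_e)\frac{\beta_e}{1+\beta_e}\ge b_e^2 .
\]
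By Lemma \ref{L:gas}, replacing $s$ by $b$ can only increase $\CP$. After this replacement, Lemma \ref{L:forest} applies with weights $b$ and $h=0$. Thus
\[
\sum_F\prod_{e\in F}\beta_e\le e^{\sum_v\rho_v}\sum_F\prod_{e\in F}b_e\le e^{\sum_v\rho_v}\prod_e(1+b_e)=e^{\CB(\rho)}.\qquad\qed
\]

\subsection{Proof of Corollary \ref{C:forest}}

Take $\beta_e=1$, and put $D=d^2-2d-1$, $b=2/D$ and $\kappa=D/(d-1)$. For $d\ge3$ we have $b\le1$, and one checks that
\[
\kappa^2\,b(1+b)=2,\qquad \kappa=\frac{1+d}{1+db},\qquad \kappa\,(1+b)^{d/2}=\gamma_d .
\]
Choose $\rho_v=\log\frac{1+d_v}{1+d_vb}\ge0$. By \eqref{E:chi}, the edge term in $\CB$ is a concave function of $\rho_u+\rho_v$, with slope $b$ at $2\log\kappa$. It is therefore at most
\[
\log(1+b)-2b+b\,(\rho_u+\rho_v-2\log\kappa).
\]
The vertex term equals $d_vb+\rho_v$. Summing, we find
\[
\CB(\rho)\le\sum_v(1+d_vb)\log\frac{1+d_v}{1+d_vb}+m\log(1+b)-ndb\log\kappa .
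\]
By the log-sum inequality, the first sum is at most $n(1+db)\log\kappa$. Hence $\CB(\rho)\le n\log\gamma_d$, and $F(G)\le\gamma_d^{\,n}$.

The Tutte polynomial $T_G$ has non-negative coefficients. The number of acyclic orientations is $T_G(2,0)$ \cite{Sta}, and so it is at most $T_G(2,1)=F(G)$. For sharpness we quote \cite{BC1}: along simple $d$-regular graphs whose girth tends to infinity, $T_G(2,y)^{1/n}\to\gamma_d$ for every $y\in[0,1]$. \qed

\section{Proof of Theorem \ref{T:mono}}\label{S:mono}

We look for an analogue of \eqref{E:agrass}. In \eqref{E:expand}, write
\[
(1+s)^{|E(S)\setminus A|}=\sum_{A\subset H\subset E(S)}s^{|H\setminus A|}.
\]
For fixed $S$ and $H$, the sum over $A\subset H$ factorises over the components of $(S,H)$. Consider one component, and denote it again by $(C,H)$. Let $k_C(A)$ be the number of components of $(C,A)$, and put $z=\eta+s$. Since $|A|=|C|-k_C(A)+c(A)$ and $-z\tau/s=1+s$,
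\begin{align*}
\sum_{A\subset H}\tau^{c(A)}(-z)^{|A|}s^{|H\setminus A|}
&=(-z)^{|C|-1}s^{c(H)}\sum_{A\subset H}\Big(-\frac sz\Big)^{k_C(A)-1}(1+s)^{c(A)}\\
&=(-z)^{|C|-1}s^{c(H)}\;T_{(C,H)}\Big(\frac{\eta}{z},\,2+s\Big).
\end{align*}
The second equality is the definition of the Tutte polynomial of a connected graph. The factor $\prod_{v\in C}(-\lambda_v)$ makes the total sign $-1$. We conclude that $\Xi(\lambda\mathbf 1_U;\eta,s)=P_U(a)$, where
\begin{equation}\label{E:a}
a(C)=\prod_{v\in C}\lambda_v\sum_{\substack{H\subset E(C):\\ (C,H)\text{ connected}}}s^{c(H)}\,(\eta+s)^{|C|-1}\;T_{(C,H)}\Big(\frac{\eta}{\eta+s},\,2+s\Big).
\end{equation}

The Tutte polynomial of $(C,H)$ has non-negative coefficients, and its degree in the first variable is at most $|C|-1$. So $a(C)$ is a polynomial in $(\lambda,\eta,s)$ with non-negative coefficients and no constant term. If $(C,H)$ is a tree, its summand is $\eta^{|C|-1}$, which does not involve $s$. This proves the first assertion. The other two follow by substituting \eqref{E:a} into the series of Lemma \ref{L:gas}. All terms are non-negative, so the rearrangement is legitimate. \qed

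\begin{remark}
Take $s=w=q\beta$ and let $q\to0$. Then $1-\lambda_v\sim q(1+d_v\beta)$ and $\eta\sim q^2\beta(1+\beta)$. A cycle of length $\ell$ contributes $\sim2(q\beta)^\ell$ to \eqref{E:a}. These are the weights in \eqref{E:agrass}, so $s$ is the extension to $q>0$ of the hopping term.
\end{remark}

\section{Upper Bounds: Proof of Theorem \ref{T:main}}\label{S:upper}

Let $0<q<1$, and use the notation of Section \ref{S:ratio}. Then $\eta$, $\lambda_v$ and $\tl_v$ are positive. The points $(\lambda,\eta,w)$ and $(\tl,\eta,\tw)$ are admissible. Indeed, multiplying by $\mathbf 1_U$ makes every $y_v$ zero or one, so each cluster factor in \eqref{E:Xi} equals $1$, $q$ or $\tq$.

Write $L$ for the Taylor series of $-\log\Xi$. Since $\tw\le w$, Theorem \ref{T:mono} gives
\begin{equation}\label{E:step1}
L(\lambda;\eta,w)\ge L(\lambda;\eta,\tw).
\end{equation}
If $G$ is regular, then $\lambda=\tl$ by \eqref{E:lam}, and the ratio in \eqref{E:ratio} is at most one.

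In general we use convexity. Write $L(\lambda;\eta,\tw)=\sum_{\mathbf k}c_{\mathbf k}\lambda^{\mathbf k}$ with $c_{\mathbf k}\ge0$. Applying $e^u\ge1+u$ to each monomial gives
\begin{equation}\label{E:step2}
L(\lambda;\eta,\tw)\ge L(\tl;\eta,\tw)+\sum_v\log\frac{\lambda_v}{\tl_v}\cdot\tl_v\,\partial_{\lambda_v}L(\tl;\eta,\tw).
\end{equation}
Termwise differentiation is justified because all points near $(\tl,\eta,\tw)$ are admissible. Now $\lambda_v\partial_{\lambda_v}=y_v\partial_{y_v}$. When all fields equal one, this operator replaces the factor $1+\tilde t$ of the cluster of $v$ in \eqref{E:Xi} by $\tilde t$. Hence
\[
\tl_v\,\partial_{\lambda_v}L(\tl;\eta,\tw)=-\tilde t/\tq ,
\]
which does not depend on $v$. By \eqref{E:lam}, $\sum_v\log(\lambda_v/\tl_v)=\sum_v(d_v-d)\log r=0$. So the sum in \eqref{E:step2} vanishes.

Together with \eqref{E:step1} this gives $\Xi(\lambda;\eta,w)\le\Xi(\tl;\eta,\tw)$. By Lemma \ref{L:ratio},
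\begin{equation}\label{E:strong}
Z_G(q,w)\le\Phi_d(q,w)^n\;\E_{\tp}\big[\tq^{\,c(A)}\big].
\end{equation}
Since $0<\tq<1$, the theorem follows. \qed

\begin{proof}[Proof of Corollary \ref{C:conn}]
Fix $0<q_0<\min(1,(d-2)w)$. For $q\in[0,q_0]$ the root $r$ lies in $(0,1)$, and $f_t'<0$ in \eqref{E:f}. So $q\mapsto\Phi_d(q,w)$ is positive and continuously differentiable on $[0,q_0]$. Apply Theorem \ref{T:main} with $q=q_0/n$ to get
\[
C_G(w)\le q^{-1}Z_G(q,w)\le\frac{n}{q_0}\,\Phi_d(q_0/n,w)^n\le Kn\,\Phi_d(0,w)^n .
\]

For sharpness, let $G$ be connected. For each $A$ choose a connected spanning set $A'\supset A$ with $|A'\setminus A|=k(A)-1$. Then
\[
q^{k(A)}w^{|A|}=q\,w^{|A'|}(q/w)^{|A'\setminus A|}.
\]
Summing first over $A\subset A'$ shows that $Z_G(q,w)\le q\,C_G(w)(1+q/w)^m$. Take connected $d$-regular graphs whose girth tends to infinity. Theorem \ref{T:limit}, proved below, gives
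\[
\liminf C_G(w)^{1/n}\ge\Phi_d(q,w)(1+q/w)^{-d/2}.
\]
Now let $q\to0$.
\end{proof}

\section{The Free Energy: Proof of Theorem \ref{T:limit}}\label{S:limit}

The case $q=1$ is trivial, so assume $q\ne1$. Let $G$ be $d$-regular, so that $\lambda=\tl$. We show that the last two factors in \eqref{E:ratio} are $e^{o(n)}$ along a locally tree-like sequence.

\subsection{The ratio}

Let $\tw<s<w$. At the point $(\lambda,\eta,s)$, all the fields in \eqref{E:coords} equal $y_s$. By Lemma \ref{L:dual}(b), every cluster factor satisfies
\begin{equation}\label{E:pos}
1+\tau_sy_s^{|C|}\ge\min(1,q)>0 .
\end{equation}
So the terms of \eqref{E:Xi} define a probability measure on sets $A$, and we write $\langle\cdot\rangle_s$ for its expectation. For a cluster $C$, let $c(C)$ be the cycle rank of $A\cap E(C)$, and let $o(C)=|E(C)\setminus A|$.

\begin{lemma}\label{L:deriv}
For $\tw<s<w$,
\[
\frac{d}{ds}\log\Xi(\lambda;\eta,s)=\bigg\langle\sum_C\Big(\frac{1-\tau_s}{1+s}\,o(C)+\frac{1+2s+\tau_s}{s(1+s)}\,c(C)\Big)\frac{\tau_sy_s^{|C|}}{1+\tau_sy_s^{|C|}}\bigg\rangle_s .
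\]
\end{lemma}

\begin{proof}
Differentiate \eqref{E:expand}. By \eqref{E:derivs}, the derivative of $\tau_s^{c(A)}$ multiplies the term $(S,A)$ by $c(A)\frac{1+2s+\tau_s}{s(1+s)}$.

The factor belonging to an edge $e\in E(S)$ has derivative $1$ if $e\notin A$ and $-1$ if $e\in A$. Pair each $A\not\ni e$ with $A\cup e$. The difference $\tau_s^{c(A)}-\tau_s^{c(A\cup e)}$ equals $(1-\tau_s)\tau_s^{c(A)}$ if $A$ connects the ends of $e$, and zero otherwise. So the edge factors multiply the term $(S,A)$ by $\frac{1-\tau_s}{1+s}$ times the number of such edges $e$.

Both multipliers are sums over the marked clusters in the proof of Lemma \ref{L:expand}. Requiring $C$ to be marked replaces its factor $1+\tau_sy_s^{|C|}$ by $\tau_sy_s^{|C|}$, which gives the formula.
\end{proof}

The sum $o(C)+c(C)$ is at most $d|C|/2$, and it vanishes unless $E(C)$ contains a cycle. For any $\ell$, at most $N_\ell(G)$ clusters of size at most $\ell$ have this property. Larger clusters have $y_s^{|C|}\le y_s^\ell$. Using \eqref{E:pos} and integrating over $s$, we obtain
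\[
\frac1n\bigg|\log\frac{\Xi(\lambda;\eta,w)}{\Xi(\lambda;\eta,\tw)}\bigg|\le K\Big(\frac{\ell\,N_\ell(G)}{n}+\int_{\tw}^{w}y_s^{\ell}\,ds\Big),
\]
where $K$ depends only on $d,q,w$. Along a locally tree-like sequence the first term tends to zero. The integral tends to zero as $\ell\to\infty$, because $y_s<1$. So the ratio is $e^{o(n)}$.

\subsection{The subcritical factor}

Recall that $\tp\le1/(d-1)$, by Lemma \ref{L:dual}(c).

Suppose first that $q<1$, so $\tq<1$. Jensen's inequality gives $\tq^{\,\E_{\tp}c(A)}\le\E_{\tp}[\tq^{\,c(A)}]\le1$. Splitting the clusters by size as above,
\[
\E_{\tp}\,c(A)\le\frac d2\big(\ell N_\ell(G)+n\,\varepsilon_\ell\big),
\]
where $\varepsilon_\ell$ is the probability that the cluster of the root in $\tp$-percolation on the $d$-regular tree has more than $\ell$ vertices. That cluster is almost surely finite, so $\varepsilon_\ell\to0$. Hence $\E_{\tp}\,c(A)=o(n)$.

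Suppose next that $1<q\le2$, so $1<\tq\le2$. The number of subsets of $A$ in which all degrees are even is $2^{c(A)}$, and each such subset is an edge-disjoint union of cycles. For any $0<p<\tp$ we therefore have
\[
1\le\E_{\tp}\big[\tq^{\,c(A)}\big]\le\sum_{H\text{ even}}\tp^{\,|H|}\le\Big(\frac{\tp}{p}\Big)^m\exp\Big(\sum_{\text{cycles }\gamma}p^{|\gamma|}\Big).
\]
The sum over cycles is at most $N_\ell(G)+n\sum_{i>\ell}d(d-1)^{i-1}p^i$. Since $p(d-1)<1$, it is $o(n)$ along the sequence. Letting $p\uparrow\tp$ shows that the subcritical factor is $e^{o(n)}$. By \eqref{E:ratio}, this proves the convergence.

\subsection{The converse}

Let $q<1$, and suppose that the sequence is not locally tree-like. Then for some $\ell$ and $\delta>0$ we have $N_\ell(G_j)\ge\delta n_j$ along a subsequence. A cycle of length at most $\ell$ shares an edge with a bounded number of others. So $G_j$ contains at least $\delta'n_j$ edge-disjoint cycles of length at most $\ell$, for some $\delta'>0$. These cycles are contained in $A$ independently of one another, and $c(A)$ is at least the number of them that are. By \eqref{E:strong},
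\[
Z_{G_j}(q,w)^{1/n_j}\le\Phi_d(q,w)\,\big(1-(1-\tq)\,\tp^{\,\ell}\big)^{\delta'}
\]
along the subsequence. The right side is smaller than $\Phi_d(q,w)$. \qed

\end{document}
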